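\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{known}{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{fct}[thm]{Fact}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}
\newcommand{\gen}[1]{\langle#1\rangle}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\trdeg}{tr.deg}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{Geometric triviality without strong minimality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when a system of rational differential equations is geometrically trivial, meaning that any algebraic dependence among its solutions forces a dependence between two of them. No minimality is assumed. The only obstructions are rational first integrals and certain factors built from Picard's case of the sixth Painlev\'e equation and a root system. For a single equation $y^{(n)}=f$, the second obstruction requires $f$ to be a quadratic polynomial in $y^{(n-1)}$ whose leading coefficient has at least three poles of residue $1/2$ in $y^{(n-2)}$. In particular, if $f$ is any polynomial, the equation is geometrically trivial if and only if it has no rational first integral. Nagloo's theorem on the second Painlev\'e equation is a special case.
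\end{abstract}
\maketitle

\section{Introduction}

This paper is about algebraic relations between solutions of an equation
\begin{equation}\label{scalar}
y^{(n)}=f(y,y',\ldots,y^{(n-1)}),
\end{equation}
where $f$ is a rational function over an algebraically closed differential field $K$ of characteristic $0$, such as $\mathbb{C}(t)^{alg}$. Call the equation \emph{geometrically trivial} if, for every differential field $F\supseteq K$ and all solutions $y_1,\ldots,y_m$ with $m\geq2$,
\begin{equation}\label{trivial}
\trdeg\big(F\gen{y_1,\ldots,y_m}/F\big)<mn\ \Longrightarrow\ \trdeg\big(F\gen{y_i,y_j}/F\big)<2n\ \text{ for some }i<j.
\end{equation}
Our starting point is the main result of Nagloo's paper \cite{Nagloo}.

\begin{known}
If $\alpha\notin\frac12+\mathbb{Z}$, then $P_{II}(\alpha):\ y''=2y^3+ty+\alpha$ is geometrically trivial.
\end{known}

Nishioka \cite{Nishioka} had treated $P_I$, and Nagloo and Pillay \cite{NagPil} the Painlev\'e equations with generic parameters. After further work of Freitag and Nagloo \cite{FN}, Eagles and Nagloo \cite{EN} recently settled the half-integer case. They also showed that all relations between generic solutions in the $P_{II}$ family come from B\"acklund transformations.

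These results concern particular equations, and they rest on strong minimality, which is usually hard to verify. Here we treat all equations \eqref{scalar} and drop that hypothesis. One obstruction to triviality is evident: a \emph{rational first integral}, that is, a rational function of $y,\ldots,y^{(n-1)}$ over some differential field $F\supseteq K$ which is not in $F$ and has derivative zero by virtue of the equation. Unless $f$ has a very special shape, there is no other.

\begin{thmA}
Let $n\geq2$. Suppose that $f$ is \emph{not} of the form
\[
f_2\cdot(y^{(n-1)})^2+f_1\cdot y^{(n-1)}+f_0,\qquad f_0,f_1,f_2\in K(y,\ldots,y^{(n-2)}),
\]
where $f_2$, as a function of $y^{(n-2)}$, has at least three simple poles of residue $1/2$. Then \eqref{scalar} is geometrically trivial if and only if it has no rational first integral.
\end{thmA}

Poles are counted in the algebraic closure of $K(y,\ldots,y^{(n-3)})$. The theorem covers every polynomial $f$, of any order and with any coefficients, and it covers $P_I$--$P_V$ with any parameters. Picard's case of $P_{VI}$ shows that ``three'' cannot be replaced by ``four''. In order two we prove more: every exception is obtained from Picard's equation by a rational substitution and the addition of a term depending on $y$ alone (Proposition \ref{ordertwo}).

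Theorem A is deduced from a criterion that holds for all rational systems. In Definition \ref{factor} we attach a differential field to each non-isotrivial elliptic curve and simply laced root system. For the root system $A_1$ it is the field generated by a generic solution of Picard's equation. A system has a \emph{Picard factor} if the field generated by its generic solution contains one of these fields.

\begin{thmB}
A rational system over $K$ is geometrically trivial if and only if it has neither a rational first integral nor a Picard factor.
\end{thmB}

Each of these factors occurs in some rational system without first integrals (Remark \ref{occur}).

Here is the plan of the proof. As in \cite{Nagloo}, the trichotomy of Hrushovski and Sokolovi\'c reduces the problem to the study of Manin kernels. (For a use of the trichotomy without a minimality assumption, see Freitag, Jaoui and Moosa \cite{FJM}. Equations with constant coefficients are known to be orthogonal to Manin kernels, cf.\ \cite{HI}.) A relation with a Manin kernel produces a unirational finite quotient of an abelian variety. The Reid--Tai criterion, in the form given by Koll\'ar and Larsen \cite{KL}, then produces a reflection, and hence a root system. For Theorem A we transport the invariant $2$-form of Picard's equation (cf.\ Manin \cite{Manin}) to \eqref{scalar}. We bound its poles by Puiseux expansions in the manner of \cite{Nishioka} and \cite{Nagloo}, and these bounds dictate the shape of $f$.

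Section 2 collects the background and makes the reduction to Manin kernels. Theorem B is proved in Section 3 and Theorem A in Section 4, where we also recover the case of $P_{II}$ without using strong minimality. Section 5 discusses what is left open.

\section{Preliminaries}

We work in a sufficiently saturated model $\mathcal{U}$ of $DCF_0$ with field of constants $\cC$; see \cite{Marker} and \cite{Pillay} for background. Throughout, $K$ is a small algebraically closed differential subfield. A \emph{rational system} over $K$ is a system
\[
x_i'=\xi_i(x_0,\ldots,x_{n-1}),\qquad 0\leq i<n,
\]
with the $\xi_i$ rational over $K$. Equation \eqref{scalar} is such a system, with $x_i=y^{(i)}$.

A solution $y=(x_0,\ldots,x_{n-1})$ is \emph{generic} over a differential field $F\supseteq K$ if $\trdeg(F(y)/F)=n$. A rational first integral is then a constant in $F(y)\setminus F$, for some $F$. Geometric triviality of a system is defined by \eqref{trivial}. The implication is automatic if some $y_i$ is not generic. So triviality says that, over every $F$, pairwise independent generic solutions are independent. For strongly minimal equations this is the notion used in \cite{Nagloo}.

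An abelian variety $B$ over $\mathcal U$ has \emph{trace zero} if no nonzero abelian subvariety descends to $\cC$. This property passes to products, subvarieties and quotients. The \emph{Manin kernel} $B^\sharp$ is the Kolchin closure of the torsion of $B$.

\begin{fct}[\cite{HS}, \cite{Hr}, \cite{Marker2}]\label{manin}
Let $B$ have trace zero and be defined over an algebraically closed differential field $F$.
\begin{enumerate}
\item[(i)] $B^\sharp$ is divisible and is the smallest Zariski dense definable subgroup of $B$. Its formation is compatible with products and homomorphisms, and $B_1\cap B^\sharp=B_1^\sharp$ for every abelian subvariety $B_1$.
\item[(ii)] If $B$ is simple, then $B^\sharp$ is strongly minimal and orthogonal to $\cC$.
\item[(iii)] $B^\sharp$ is one-based. Hence the Zariski locus over $F$ of any $b\in B^\sharp$ is a translate of an abelian subvariety, and if this locus is $B$ then $b$ is generic in $B^\sharp$ over $F$.
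\end{enumerate}
\end{fct}

\begin{rmk}\label{linear}
Let $A_1,\ldots,A_r$ be simple of trace zero over $F$, and let $a_i\in A_i^\sharp$. Suppose there is no relation $\sum_i\phi_i(a_i)\in A_j(F)$ with $\phi_i\in\Hom(A_i,A_j)$ not all zero. Then $(a_1,\ldots,a_r)$ is Zariski generic in $\prod A_i$, and generic in $\prod A_i^\sharp$, over $F$. This follows from (iii), because a proper abelian subvariety of $\prod A_i$ is killed by a nonzero homomorphism to some $A_j$.
\end{rmk}

A stationary type is \emph{minimal} if it has $U$-rank $1$.

\begin{fct}[\cite{HS}; see also \cite{Marker2}]\label{trich}
A minimal type which is not trivial is nonorthogonal either to $\cC$ or to $A^\sharp$ for some simple abelian variety $A$ of trace zero.
\end{fct}

\begin{fct}[{\cite[Ch.~1, \S4 and Ch.~2, \S5]{Pillay}}]\label{dom}
Let $M$ be an $\aleph_1$-saturated model and $y$ a tuple of finite rank over $M$. There is a finite $M$-independent tuple $b$ of realizations of minimal types over $M$ which is domination equivalent to $y$: a set is independent from $y$ over $M$ if and only if it is independent from $b$ over $M$. Moreover, nonorthogonal minimal types over $M$ have realizations that are interalgebraic over $M$.
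\end{fct}

The next lemma is a standard consequence of these facts.

\begin{lem}\label{reduce}
A rational system fails to be geometrically trivial if and only if it has a rational first integral or the following holds.
\begin{enumerate}
\item[$(\sharp)$] There are an algebraically closed differential field $F\supseteq K$, a solution $y$ generic over $F$, and a simple abelian variety $A$ over $F$ of trace zero, such that $A^\sharp(F(y)^{alg})\neq A^\sharp(F)$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose one of the two alternatives holds. Then, for some algebraically closed $F$ and generic $y$, the field $F(y)^{alg}$ contains a generic point $c$ of a strongly minimal group, namely $(\cC,+)$ or $A^\sharp$. Take independent generic points $c_1,c_2$ of this group and put $c_3=c_1+c_2$. Choose successively $y_1,y_2,y_3$ with $tp(y_ic_i/F)=tp(yc/F)$, and with $y_i$ independent over $F\gen{c_i}$ from $c_1,c_2$ and the earlier $y_j$. The $c_i$ are pairwise independent over $F$, so by transitivity the $y_i$ are too. The $y_i$ are not independent, because the $c_i$ are not.

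Suppose neither alternative holds, and let $y_1,\ldots,y_m$ be pairwise independent generic solutions over $F$. We may replace $F$ by an $\aleph_1$-saturated model $M$ independent from $(y_1,\ldots,y_m)$ over $F$. Let $b_i=(b_{ij})_j$ be given for $y_i$ by Fact \ref{dom}. Each $b_{ij}$ is algebraic over $M(y_i)$, and the $b_{ij}$ are pairwise independent over $M$.

A new constant algebraic over a generic solution would give a rational first integral among the coefficients of its minimal polynomial. So, by Fact \ref{trich}, each $tp(b_{ij}/M)$ is trivial. In a minimal dependent set of $b_{ij}$'s all the types would be nonorthogonal, so up to interalgebraicity the set would consist of realizations of one trivial type. Such a set has two elements, which is impossible. Thus $b_1,\ldots,b_m$ are independent. Replacing the $b_i$ by the $y_i$ one at a time, we find that $y_1,\ldots,y_m$ are independent.
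\end{proof}

We will need the Manin kernel of an elliptic curve explicitly. An elliptic curve $E$ over $K$ of trace zero has $\End(E)=\mathbb{Z}$ and can be written as
\[
Y^2=R(q)=q(q-1)(q-\lambda),\qquad\lambda\in K,\quad\lambda'\neq0 .
\]

\begin{fct}[\cite{Manin}, \cite{NagPil}]
$E^\sharp$ has order two. A point $(q,Y)$ with $Y\neq0$ lies in $E^\sharp$ if and only if $q$ satisfies \emph{Picard's equation}
\begin{equation}\label{picard}
q''=\Phi(q,q'):=\frac{R_q(q)}{2R(q)}\,q'^2+\Big(\kappa-\frac{\lambda'}{q-\lambda}\Big)q'+\frac{\lambda'^2\,q(q-1)}{2\lambda(\lambda-1)(q-\lambda)},
\end{equation}
where $R_q=\partial R/\partial q$ and $\kappa=\lambda''/\lambda'-\lambda'/\lambda-\lambda'/(\lambda-1)$.
\end{fct}

This is $P_{VI}(0,0,0,\frac12)$ with $\lambda$ as independent variable.

\section{Rational systems and Manin kernels}

\begin{defn}\label{factor}
Let $E$ be an elliptic curve over $K$ of trace zero. Let $\Sigma$ be a nonempty root system, possibly reducible, whose roots all have the same length, and let $Q$ be its root lattice. The finite group $\Aut(\Sigma)$ acts on $E\otimes Q\cong E^{\operatorname{rk}\Sigma}$. It therefore acts on $K\gen{u}$, where $u$ is generic in $(E\otimes Q)^\sharp$ over $K$. Put
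\[
P(E,\Sigma)=K\gen{u}^{\Aut(\Sigma)} .
\]
A rational system with generic solution $y$ has a \emph{Picard factor} if some $P(E,\Sigma)$ embeds over $K$ in the differential field $K(y)$.
\end{defn}

The transcendence degree of $P(E,\Sigma)$ is $2\operatorname{rk}\Sigma$, and $P(E,A_1)=K(q,q')$ for a generic solution $q$ of \eqref{picard}.

We first remove the extra parameters from $(\sharp)$.

\begin{lem}\label{descent}
Suppose $(\sharp)$ holds. Then there are a finite Galois extension $W_0/K(y)$ with group $\Gamma$, a simple abelian variety $A$ over $K$ of trace zero, and a point $b\in A^\sharp(W_0)\setminus A(K)$ with $\sum_{\gamma\in\Gamma}\gamma b=0$.
\end{lem}

\begin{proof}
Enlarging $F$ independently from $y$, we may take it to be a $|K|^+$-saturated and strongly $|K|^+$-homogeneous model $M$. The fixed field of the group $\Aut(M/K)$ of differential automorphisms is then $K$.

For $A$ simple of trace zero over $M$, put $V_A=A^\sharp(M(y)^{alg})/A^\sharp(M)$. This group is divisible and torsion free, so it is a vector space over the division algebra $\End(A)\otimes\mathbb{Q}$. It depends only on the isogeny class of $A$. By Remark \ref{linear}, the sum of the dimensions of the $V_A$ over all isogeny classes is at most $n$. Hence the subgroup of the absolute Galois group of $M(y)$ acting trivially on every $V_A$ is open and normal. Let $W$ be its fixed field.

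Every element of $\Aut(M/K)$ extends to a differential automorphism of $M(y)^{alg}$ fixing $y$, and by construction the extension preserves $W$. So the branch divisor of $W$ in $\mathbb{A}^n_M$ is defined over $K$. In characteristic $0$, the \'etale fundamental group of a variety is unchanged by an extension of algebraically closed base fields \cite[XIII, 4.6]{SGA}. Therefore $W=MW_0$ for a Galois extension $W_0/K(y)$ with the same group $\Gamma$.

Choose $A$ and $a$ representing a nonzero element of $V_A$. Replacing $a$ by the sum of its conjugates over $W$ multiplies its class by a positive integer, so we may assume $a\in A^\sharp(W)$. If $Z$ is a smooth projective model of $W_0$, then $a$ is a nonconstant map $Z_M\to A$. Since $A$ is simple, it is a quotient of $\operatorname{Alb}(Z)_M$. All algebraic subgroups of $\operatorname{Alb}(Z)_M$ are defined over $K$. So we may take $A$ to be defined over $K$, and $a=a_0+a_1$ with $a_0\in A(W_0)$ and $a_1\in A(M)$. Put
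\[
b=\sum_{\gamma}(a-\gamma a)=\sum_{\gamma}(a_0-\gamma a_0)\in A^\sharp(W_0).
\]
Then $\sum_\gamma\gamma b=0$. Since $M(y)$ is a rational function field, $\sum_\gamma\gamma a\in A(M(y))=A(M)$. Thus $b\equiv|\Gamma|a$ modulo $A(M)$, and $b\notin A(K)$.
\end{proof}

The \emph{age} of a complex linear map of finite order with eigenvalues $e^{2\pi ir_j}$, $0\leq r_j<1$, is $\sum r_j$. We use the following case of the Reid--Tai criterion.

\begin{fct}[{\cite[Theorem 2]{KL}}]\label{RT}
Let $B\neq0$ be a complex abelian variety and $G$ a finite group of automorphisms of $B$ fixing $0$. If $B/G$ is uniruled, then some $g\neq1$ in $G$ has age less than $1$ on the tangent space $T_0B$.
\end{fct}

\begin{lem}\label{reflection}
Let $B\neq0$ be an abelian variety over $K$ of trace zero, and $G$ a finite group of automorphisms of $B$ fixing $0$. If $B/G$ is unirational, there is $g\in G$ such that $g^2=1$ and $(g-1)B$ is an elliptic curve.
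\end{lem}

\begin{proof}
Embed in $\mathbb{C}$ a countable algebraically closed field over which $B$, $G$ and a unirational parametrization are defined. Take $g$ as in Fact \ref{RT}.

Suppose that $g$ has an eigenvalue of order $m\geq3$. Let $B_m\neq0$ be the identity component of the kernel of the $m$-th cyclotomic polynomial in $g$, and let $T=T_0B_m$. Then $H=H_1(B_m,\mathbb{Q})$ is a vector space over $\mathbb{Q}(\zeta_m)$, and $H\otimes\mathbb{C}=T\oplus\overline{T}$. Two distinct conjugate eigenvalues contribute $1$ to the age, so $g$ has no common eigenvalue on $T$ and $\overline T$. The projection onto $T$ is therefore a complex polynomial in $g$, and every $\mathbb{Q}(\zeta_m)$-line in $H$ is a Hodge substructure. Such a line gives a nonzero abelian subvariety with complex multiplication. It descends to $\mathbb{Q}^{alg}\subseteq\cC$, contrary to the hypothesis on $B$.

So all eigenvalues of $g$ are $\pm1$. As the age is less than $1$ and $g\neq1$, the eigenvalue $-1$ occurs exactly once.
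\end{proof}

\begin{proof}[Proof of Theorem B]
By Lemma \ref{reduce} it suffices to show that $(\sharp)$ is equivalent to the existence of a Picard factor. A Picard factor puts a generic point of $E^\sharp$ in $K(y)^{alg}$, which gives $(\sharp)$. Conversely assume $(\sharp)$, and take $W_0,\Gamma,A,b$ as in Lemma \ref{descent}.

\medskip\noindent
{\bf Claim 1:} There are an abelian variety $B\neq0$ over $K$ of trace zero, a finite group $G\subseteq\Aut(B)$, and a point $u\in B^\sharp(W_0)$, Zariski generic in $B$ over $K$, whose set of conjugates over $K(y)$ is $Gu$. We can arrange that $0$ and $B$ are the only $G$-stable abelian subvarieties.

\noindent{\em Proof:} Let $u=(\gamma b)_{\gamma}\in A^\Gamma$. Its conjugates are the points $\rho(\gamma)u$, where $\rho$ is the regular permutation action of $\Gamma$ on the factors. By Fact \ref{manin}(iii), the locus of $u$ over $K$ is $c+B$ for some $K$-point $c$ and some abelian subvariety $B\neq0$. This locus is $\rho$-stable, so $B$ is $\rho$-stable and $c-\rho(\gamma)c\in B$ for all $\gamma$. The endomorphism $\sum\rho(\gamma)$ kills $u$, hence also $c$. Summing over $\gamma$ gives $|\Gamma|c\in B$, so $|\Gamma|u$ is Zariski generic in $B$. Now divide $B$ by a maximal proper $\rho$-stable abelian subvariety, and take the images of $|\Gamma|u$ and $\Gamma$. This proves the claim.

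\medskip
It follows that $K(B/G)=K(u)^G\subseteq K(y)$, so $B/G$ is unirational. Take $g$ as in Lemma \ref{reflection} and put $E=(g-1)B$. The curves $hE$, $h\in G$, generate a nonzero $G$-stable abelian subvariety, which must be $B$. So $B$ is isogenous to a power of $E$, and $\Lambda=\Hom(E,B)$ is a lattice of rank $\dim B$. Give it a $G$-invariant positive definite inner product. Let $\alpha\in\Lambda$ be the inclusion, let $\Sigma=G\alpha$, and let $Q$ be the subgroup generated by $\Sigma$.

\medskip\noindent
{\bf Claim 2:} $\Sigma$ is a root system with all roots of the same length, and evaluation $E\otimes Q\to B$ is a $G$-equivariant isogeny.

\noindent{\em Proof:} We have $g\alpha=-\alpha$. For $\beta\in\Lambda$ the map $(g-1)\beta$ sends $E$ to $E$, so it lies in $\mathbb{Z}\alpha$ because $\End(E)=\mathbb{Z}$. Thus $g$ is the orthogonal reflection in $\alpha$, and $2(\beta,\alpha)/(\alpha,\alpha)\in\mathbb{Z}$. Conjugating by $G$ gives the same for every element of $\Sigma$. These reflections lie in $G$, so they preserve $\Sigma$. The evaluation map is equivariant and surjective, and $\operatorname{rk}Q\leq\dim B$. This proves the claim.

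\medskip
Choose an equivariant isogeny $\psi:B\to E\otimes Q$. By Fact \ref{manin}, $\psi(u)$ is generic in $(E\otimes Q)^\sharp$ over $K$. Its conjugates over $K(y)$ lie in its $\Aut(\Sigma)$-orbit. Hence every element of $K\gen{\psi(u)}^{\Aut(\Sigma)}$ is fixed by $\Gamma$, and so lies in $K(y)$.
\end{proof}

\begin{rmk}\label{occur}
Every $P(E,\Sigma)$ is a factor of a rational system without first integrals. Let $\mathcal{W}$ be the Weyl group, $r$ the rank, and $u$ as in Definition \ref{factor}. By Looijenga's theorem \cite{Loo}, $(E\otimes Q)/\mathcal W$ is a product of weighted projective spaces, so $K(u)^{\mathcal W}$ is purely transcendental over $K$. The $K(u)$-span of $1$ and the first derivatives of the elements of $K(u)$ has dimension $r+1$ and generates $K\gen{u}$. The group $\mathcal W$ acts on it semilinearly, so by Hilbert's Theorem 90 it has an invariant basis $1,w_1,\ldots,w_r$. Then $K\gen{u}^{\mathcal W}=K(u)^{\mathcal W}(w_1,\ldots,w_r)$ is purely transcendental, so it is generated by a generic solution of a rational system. It contains $P(E,\Sigma)$, and there is no first integral by Fact \ref{manin}(ii).
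\end{rmk}

\section{Geometric triviality and the equations $y^{(n)}=f$}

Fix an equation \eqref{scalar} with $n\geq2$ and a solution $y$ generic over $K$. Put
\[
x_i=y^{(i)},\qquad x=x_{n-2},\qquad z=x_{n-1},\qquad k=K(x_0,\ldots,x_{n-2}),\qquad L=k(z).
\]
We write $\bar k$ and $\bar L$ for the algebraic closures.

We will expand elements of $\bar L$ at the points of the $z$-line. For $\beta\in\bar k$ put $s=z-\beta$, and for $\beta=\infty$ put $s=1/z$. Embed $\bar L$ over $\bar k(s)$ in the field of Puiseux series $\bar k\gen{\gen{s}}$, and let $v$ be the valuation with $v(s)=1$. Let $\delta$ be the derivation of $\bar k$ which extends that of $K$ and kills $x_0,\ldots,x_{n-2}$, and let $\partial_j=\partial/\partial x_j$ for $j\leq n-2$. They act on series coefficientwise. For all $r\in\bar L$,
\begin{equation}\label{chain}
r'=s'\,\partial_sr+\delta r+\sum_{j=0}^{n-2}x_{j+1}\,\partial_jr ,
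\end{equation}
since both sides are derivations that agree on $K(x_0,\ldots,x_{n-2},s)$. Note that $s'\in\bar k(s)$, and that $s'=-s^2f$ when $\beta=\infty$. Write $\deg_zf$ for the order of the pole of $f$ at $z=\infty$. By \eqref{chain} there are three cases.
\begin{enumerate}
\item[(a)] $\beta$ is finite and $v(s')\geq1$. Then $v(r')\geq v(r)$ for all $r$.
\item[(b)] $\beta$ is finite and $v(s')\leq0$, or $\beta=\infty$ and $\deg_zf\geq3$. Put $e=1-v(s')$, so that $e\geq1$, and $e\geq2$ if $\beta=\infty$. For $r\neq0$ we have $v(r')=v(r)-e$ if $v(r)\neq0$, and $v(r')>-e$ if $v(r)=0$.
\item[(c)] $\beta=\infty$ and $\deg_zf\leq2$. Then $v(r')\geq v(r)-1$ for all $r$.
\end{enumerate}

Let $E:Y^2=R(q)$ be as in Section 2, and let $a\in E^\sharp(\bar L)\setminus E(K)$. The point $a$ has a reduction in $E(\bar k)$ with respect to $v$. After adding a torsion point to $a$, we may assume that this reduction is not $2$-torsion. Then $a=(q,Y)$ with $v(q)=v(R(q))=0$, and we say that $a$ is \emph{normalized at $\beta$}.

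\begin{lem}\label{nopole}
If $a=(q,Y)$ is normalized at $\beta$, then $v(q')\geq0$ in cases {\rm(a)} and {\rm(b)}, and $v(q')\geq-1$ in case {\rm(c)}.
\end{lem}

\begin{proof}
Only case (b) needs an argument. There $v(q')>-e$. If $v(q')<0$, then $v(q'')=v(q')-e<2v(q')$, whereas \eqref{picard} gives $v(q'')\geq2v(q')$.
\end{proof}

The derivation extends to the K\"ahler differentials $\Omega_{\bar L/K}$ by $(g\,dh)'=g'\,dh+g\,dh'$, and to $2$-forms by the Leibniz rule. For $a\in E(\bar L)$ let $\eta(a)\in\Omega_{\bar L/K}$ be the pullback of the invariant differential $dq/Y$. The map $\eta$ is additive and vanishes on $E(K)$. For $a=(q,Y)\notin E(K)$ put
\[
\omega(a)=\eta(a)\wedge\eta(a)'=\frac{dq\wedge dq'}{R(q)} .
\]
Normalizing $a$ does not change $\omega(a)$. From \eqref{picard} we read off $\partial\Phi/\partial q'=\kappa+R(q)'/R(q)$. Hence, whether or not $a\in E^\sharp$,
\begin{equation}\label{invariance}
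\omega(a)'=\kappa\,\omega(a)+\frac{dq\wedge d\big(q''-\Phi(q,q')\big)}{R(q)} .
\end{equation}

\begin{prop}\label{main}
Suppose that \eqref{scalar} has a Picard factor. Then $f=f_2z^2+f_1z+f_0$ with $f_i\in k$, and $f_2$, as a function of $x$, has at least three simple poles of residue $1/2$.
\end{prop}

\begin{proof}
For some $E$ there is a point of $E^\sharp(\bar L)\setminus E(K)$. Let $S$ be the set of its conjugates over $L$, and put $\omega=\sum_{a\in S}\omega(a)$. This form is Galois invariant, so
\[
\omega=\sum_{j\leq n-2}M_j\,dz\wedge dx_j+\sum_{i<j\leq n-2}N_{ij}\,dx_i\wedge dx_j,\qquad M_j,N_{ij}\in L .
\]
By \eqref{invariance}, $\omega'=\kappa\omega$.

\medskip\noindent
{\bf Claim 1:} Some $M_j$ is nonzero.

\noindent{\em Proof:} The image of $S$ generates a free abelian subgroup of $E^\sharp(\bar L)/E^\sharp(K)$. Let $b_1,\ldots,b_r$ represent a basis, and put $\eta_i=\eta(b_i)$. By Remark \ref{linear} the $b_i$ are independent generic points of $E^\sharp$. So the $2r$ forms $\eta_i,\eta_i'$ are linearly independent over $\bar L$. By \eqref{picard}, their span is stable under the derivation.

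Write $a\equiv\sum_im_{ai}b_i$ for $a\in S$. Then $\omega=\sum_{i,j}g_{ij}\,\eta_i\wedge\eta_j'$, where the matrix $g_{ij}=\sum_am_{ai}m_{aj}$ is positive definite. If all $M_j$ vanish, contraction with $\partial_z$ gives
\[
\sum_{i,j}g_{ij}\big(\eta_i(\partial_z)\,\eta_j'-\eta_j'(\partial_z)\,\eta_i\big)=0 .
\]
Hence $dz$ occurs in none of the $\eta_i,\eta_i'$, and so in no derivative of $\eta_1$. But if $l$ is the largest index such that $dx_l$ occurs in $\eta_1$, then $dz=dx_{n-1}$ occurs in $\eta_1^{(n-1-l)}$. This is a contradiction.

\medskip\noindent
{\bf Claim 2:} All $M_j$ and $N_{ij}$ lie in $k[z]$.

\noindent{\em Proof:} Let $\beta\in\bar k$, and normalize each $a\in S$ at $\beta$. By Lemma \ref{nopole}, $v(q')\geq0$ for each of them. If $v(r)\geq0$, then $v(\partial_jr)\geq0$ and $v(\partial_sr)>-1$. So the coefficients of each $\omega(a)$ in the basis $ds\wedge dx_j$, $dx_i\wedge dx_j$ have valuation greater than $-1$. Now $dz=ds+\sum_j\partial_j\beta\,dx_j$, so the change of basis has entries in $\bar k$. Therefore $M_j$ and $N_{ij}$ have valuation greater than $-1$. Being rational in $z$, they have no pole at $\beta$.

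\medskip\noindent
{\bf Claim 3:} We have $\deg_zf\leq2$, $M_j\in k$ and $\deg_zN_{ij}\leq1$. Moreover some $a\in S$, once normalized at $\infty$, has $v(q')=-1$.

\noindent{\em Proof:} Take $\beta=\infty$, normalize each $a\in S$, and let $\mu$ be the least of the values $v(q')$. The derivations $z\partial_z=-s\partial_s$ and $\partial_j$ do not lower $v$. Evaluating $\omega$ on pairs of them gives $v(zM_j)\geq\mu$ and $v(N_{ij})\geq\mu$. By Claims 1 and 2, $v(zM_j)\leq-1$ for some $j$. So, by Lemma \ref{nopole}, we are in case (c) and $\mu=-1$. The degree bounds follow.

\medskip\noindent
{\bf Claim 4:} $f=f_2z^2+f_1z+f_0$ with $f_i\in k$.

\noindent{\em Proof:} Comparing the coefficients of $dz\wedge dx_j$ in $\omega'=\kappa\omega$ gives
\[
M_j'+M_j\,\partial_zf+M_{j-1}-N_{j,n-2}=\kappa M_j,
\]
where $M_{-1}=N_{n-2,n-2}=0$. Since $M_j\in k$, its derivative $M_j'$ is a polynomial in $z$ of degree at most $1$. Choosing $j$ with $M_j\neq0$, we see from Claim 3 that the same is true of $\partial_zf$.

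\medskip
It remains to examine $f_2$. Take a normalized point $a=(q,Y)$ with $v(q')=-1$ as in Claim 3, and let $a_0=(q_0,Y_0)\in E(\bar k)$ be its reduction. Let dots denote terms of higher valuation. By \eqref{chain}, if $r=r_0z^l+\cdots$ then $r'=(\partial_xr_0+lf_2r_0)z^{l+1}+\cdots$. So
\[
q'=\partial_xq_0\cdot z+\cdots,\qquad q''=(\partial_x^2q_0+f_2\,\partial_xq_0)z^2+\cdots ,
\]
and $\partial_xq_0\neq0$. The coefficient of $z^2$ in \eqref{picard} gives
\[
\partial_x^2q_0+f_2\,\partial_xq_0=\frac{R_q(q_0)}{2R(q_0)}(\partial_xq_0)^2 .
\]
In terms of $h=\partial_xq_0/Y_0$, this reads
\begin{equation}\label{logder}
f_2=-\partial_xh/h .
\end{equation}
Let $k_0=K(x_0,\ldots,x_{n-3})^{alg}$. Choose a smooth projective curve $C$ over $k_0$ whose function field is Galois over $k_0(x)$ and contains $q_0,Y_0$. Then $a_0$ is a nonconstant morphism $C\to E$, and $h\,dx=a_0^*(dq/Y)$ is holomorphic on $C$.

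\medskip\noindent
{\bf Claim 5:} $h^2\in k_0(x)$.

\noindent{\em Proof:} Let $\sigma$ be in the Galois group. By \eqref{logder}, $\zeta=\sigma h/h$ is killed by $\partial_x$, so it lies in $k_0$. Since $\sigma$ has finite order, $\zeta$ is a root of unity. The map $(a_0,\sigma a_0):C\to E\times E$ pulls a nonzero invariant differential back to zero, so the induced homomorphism $\operatorname{Jac}(C)\to E\times E$ is not surjective. As $\End(E)=\mathbb{Z}$, some nontrivial integer combination of $a_0$ and $\sigma a_0$ is a constant map. Pulling back $dq/Y$ shows that $\zeta\in\mathbb{Q}$. So $\zeta=\pm1$, which proves the claim.

\medskip
Thus $h^2dx^2$ is a nonzero rational quadratic differential on $\mathbb{P}^1$. If it has order $\nu$ at a point, then its pullback has order $d(\nu+2)-2$ at a point of $C$ above it with ramification index $d$. The pullback is holomorphic, so $\nu\geq-1$. The orders add up to $-4$. Hence there are at least four simple poles, and at least three of them are finite. By \eqref{logder}, $f_2=-\frac12\partial_x(h^2)/h^2$ has a simple pole of residue $1/2$ at each of these.
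\end{proof}

Theorem A follows at once from Theorem B and Proposition \ref{main}. In order two the argument also determines $f_1$.

\begin{prop}\label{ordertwo}
Suppose that $y''=f(y,y')$ has no rational first integral and is not geometrically trivial. Then there are $\lambda\in K$ with $\lambda'\neq0$, and $\varphi,g\in K(y)$ with $\varphi\notin K$, such that the equation can be written as
\begin{equation}\label{PVItype}
\varphi(y)''=\Phi\big(\varphi(y),\varphi(y)'\big)+g(y).
\end{equation}
\end{prop}

\begin{proof}
Here $x=y$ and $z=y'$. By Theorem B there is a Picard factor, and its root system has rank one. So there is $a=(q,Y)\in E^\sharp$ with $q\in L\setminus K$, and we may take $S=\{a,-a\}$ above. The reduction of $a$ at $\infty$ is not in $E(K)$, since this was shown for a torsion translate of $\pm a$. Hence $q=\varphi+O(1/z)$ with $\varphi\in K(y)\setminus K$, and $q'=\varphi_yz+O(1)$. It follows that
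\[
\omega(a)=\Big(\frac{\varphi_y^2}{R(\varphi)}+O(1/z)\Big)\,dy\wedge dz .
\]
Since $\omega=2\omega(a)$, Claim 3 of the previous proof shows that the error term vanishes. So $\omega(a)=d\varphi\wedge d\varphi'/R(\varphi)=\omega(a_0)$, where $a_0=(\varphi,\sqrt{R(\varphi)})$. Apply \eqref{invariance} to both $a$ and $a_0$. We get $d\varphi\wedge dg=0$ for $g=\varphi''-\Phi(\varphi,\varphi')\in L$, that is, $g\in K(y)$.
\end{proof}

\begin{cor}\label{list}
Each of the following equations is geometrically trivial if and only if it has no rational first integral. In particular, it is geometrically trivial if it is strongly minimal.
\begin{enumerate}
\item[(i)] $y^{(n)}=P(y,\ldots,y^{(n-1)})$, for any $n\geq2$ and any polynomial $P$ over $K$.
\item[(ii)] The Painlev\'e equations $P_I,\ldots,P_V$, with any parameters.
\end{enumerate}
\end{cor}

\begin{proof}
In (i), which includes $P_I$ and $P_{II}$, the coefficients have no poles. For $P_{III}$, $P_{IV}$ and $P_V$ the coefficient $f_2$ is $\frac1y$, $\frac1{2y}$ and $\frac1{2y}+\frac1{y-1}$ respectively. So Theorem A applies. If $c\in F\gen{y}\setminus F$ is a first integral, then $F\gen{y}$ has transcendence degree $n-1$ over $F(c)$, so the equation is not strongly minimal.
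\end{proof}

First integrals can often be excluded directly. As an illustration we recover the theorem of \cite{Nagloo}, together with its extension to half-integers in \cite{EN}. The use of weights is familiar from the irreducibility proofs, as in \cite{UW}.

\begin{cor}
$P_{II}(\alpha)$ is geometrically trivial for every $\alpha\in\mathbb{C}$.
\end{cor}

\begin{proof}
Suppose $I\in F(y,z)\setminus F$ has $I'=0$, where $z=y'$. Give $y$ and $z$ the weights $1$ and $2$. The derivation is the sum of $D_1=z\partial_y+2y^3\partial_z$, of weight $1$, and terms of weight at most $0$. Put $H=z^2-y^4-ty^2-2\alpha y$. Then $H'=-y^2$, and $H$ has leading form $H_0=z^2-y^4$.

Regard $F(y,z)$ as the function field of the genus one curve $z^2=y^4+H_0$ over $F(H_0)$. On this curve $dr=D_1r\cdot dy/z$, and neither $dy/z$ nor $y^2dy/z$ is exact. So the homogeneous elements of $\ker D_1$ are the $cH_0^j$ with $c\in F$ and $j\in\mathbb{Z}$, and no nonzero $cH_0^j$ or $cy^2H_0^j$ is in the image of $D_1$.

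Subtract terms $c_jH^j$ from $I$ for as long as the leading form of the remainder lies in $\ker D_1$. In the completion with respect to the weight this gives $I=T+J$ with $T=\sum c_jH^j$, where either $J=0$ or the leading form $J_0$ satisfies $D_1J_0\neq0$. Now
\[
-J'=T'=\sum c_j'H^j-y^2\sum jc_jH^{j-1}.
\]
The two parts on the right, when nonzero, have different weights modulo $4$. If $J=0$ both vanish, so $I\in F$, a contradiction. If $J\neq0$, comparing leading forms shows that $D_1J_0$ is $cH_0^j$ or $cy^2H_0^j$, again a contradiction. Now apply Corollary \ref{list}.
\end{proof}

\section{Further comments}

The second half of the proof of Lemma \ref{reduce} does not use that the $y_i$ solve the same system. So pairwise independent generic solutions of different geometrically trivial systems are also independent. This applies, for example, to any collection of polynomial equations \eqref{scalar} without rational first integrals.

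The conclusion of Theorem A cannot be strengthened to $\omega$-categoricity. The third order equation of the $j$-function has $f_2=3/(2y')$, so the theorem applies to it. Freitag and Scanlon \cite{FS} showed that it is strongly minimal and not $\omega$-categorical.

Theorem B is an exact criterion, but the conditions of Propositions \ref{main} and \ref{ordertwo} are only necessary for a Picard factor. Every $P_{VI}$ has the form \eqref{PVItype} with $\varphi(y)=y$. It is geometrically trivial for generic parameters, and it is not for the parameters in the B\"acklund orbit of Picard's (see \cite{NagPil}, \cite{FN}). We have not determined which pairs $(\varphi,g)$ actually occur.

\begin{ques}
Is there an algorithm which decides whether an equation \eqref{PVItype} over $\mathbb{Q}(t)^{alg}$ has a Picard factor?
\end{ques}

\begin{thebibliography}{99}

\bibitem{EN} C. Eagles and J. Nagloo, On transformations in the second Painlev\'e family, arXiv:2611.17179, 2026.

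\bibitem{FJM} J. Freitag, R. Jaoui and R. Moosa, When any three solutions are independent, Invent. Math. 230 (2022), 1249--1265.

\bibitem{FN} J. Freitag and J. Nagloo, Algebraic relations between solutions of Painlev\'e equations, arXiv:1710.03304.

\bibitem{FS} J. Freitag and T. Scanlon, Strong minimality and the $j$-function, J. Eur. Math. Soc. 20 (2018), 119--136.

\bibitem{SGA} A. Grothendieck, {\em Rev\^etements \'etales et groupe fondamental} (SGA 1), Lecture Notes in Mathematics 224, Springer, 1971.

\bibitem{Hr} E. Hrushovski, The Mordell--Lang conjecture for function fields, J. Amer. Math. Soc. 9 (1996), 667--690.

\bibitem{HI} E. Hrushovski and M. Itai, On model complete differential fields, Trans. Amer. Math. Soc. 355 (2003), 4267--4296.

\bibitem{HS} E. Hrushovski and \v{Z}. Sokolovi\'c, Strongly minimal sets in differentially closed fields, unpublished manuscript, 1994.

\bibitem{KL} J. Koll\'ar and M. Larsen, Quotients of Calabi--Yau varieties, in {\em Algebra, Arithmetic, and Geometry}, Vol. II, Progr. Math. 270, Birkh\"auser, 2009, 179--211.

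\bibitem{Loo} E. Looijenga, Root systems and elliptic curves, Invent. Math. 38 (1976), 17--32.

\bibitem{Manin} Yu. I. Manin, Sixth Painlev\'e equation, universal elliptic curve, and mirror of $\mathbb{P}^2$, Amer. Math. Soc. Transl. Ser. 2, 186 (1998), 131--151.

\bibitem{Marker} D. Marker, Model theory of differential fields, in {\em Model Theory of Fields}, second edition, Lecture Notes in Logic 5, ASL, 2006.

\bibitem{Marker2} D. Marker, Manin kernels, in {\em Connections between Model Theory and Algebraic and Analytic Geometry}, Quaderni di Matematica 6, 2000.

\bibitem{Nagloo} J. Nagloo, Geometric triviality of the strongly minimal second Painlev\'e equations, Ann. Pure Appl. Logic 166 (2015), 358--368.

\bibitem{NagPil} J. Nagloo and A. Pillay, On algebraic relations between solutions of a generic Painlev\'e equation, J. Reine Angew. Math. 726 (2017), 1--27.

\bibitem{Nishioka} K. Nishioka, Algebraic independence of Painlev\'e first transcendents, Funkcial. Ekvac. 47 (2004), 351--360.

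\bibitem{Pillay} A. Pillay, {\em Geometric Stability Theory}, Oxford University Press, 1996.

\bibitem{UW} H. Umemura and H. Watanabe, Solutions of the second and fourth Painlev\'e equations, I, Nagoya Math. J. 148 (1997), 151--198.

\end{thebibliography}
\end{document}
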